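\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}{n_{\mathrm m}}
\newcommand{\nv}{n_{\mathrm e}}
\newcommand{\Vb}{V^{\mathrm{bare}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}
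\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Borel summability of the $\Phi^4_{4-\eps}$ model\\ in the whole subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $\Phi^4_d$ model on the torus for real dimensions $3\le d<4$. Berglund, Klose and Tapia have shown that its BPHZ-renormalised partition function has a formal expansion whose terms are bounded in the ultraviolet cut-off. We prove that the partition function itself converges as a smooth cut-off is removed, for every coupling constant $\alpha$ with $|\arg\alpha|<3\pi/2$, and that its logarithm is the Borel sum of the expansion. The Borel transform is holomorphic in $\C\setminus(-\infty,-S]$ and singular at $-S$, where $S$ is the instanton action. We also obtain convergence of the Gibbs measures and Borel summability of their correlation functions. The proof rests on an explicit barrier for Polchinski's equation on complex fields.
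\end{abstract}

\leftline{\small 2020 {\it Mathematical Subject Classification.\/} 81T08, 81T15, 81T17, 40G10.}

\tableofcontents

\section{Introduction}

The $\Phi^4_d$ model is a quartic perturbation of the Gaussian free field. Its perturbation series is typically divergent, so one has to ask whether the series determines the model. In integer dimensions the answer is classical. Borel summability was proved by Eckmann, Magnen and S\'en\'eor~\cite{EMS} for $d=2$, and by Magnen and S\'en\'eor~\cite{MS} for $d=3$, using cluster and phase-cell expansions. The growth of the coefficients predicted by Lipatov was established in~\cite{Breen} for $d=2$ and in~\cite{MR,FR} for $d=3$.

Dimensions $3<d<4$ are modelled by a fractional covariance in three dimensions~\cite{BMS}. The number of counterterms then grows without bound as $d\to4$. Stochastic quantisation has given a priori bounds for the dynamics in this whole range~\cite{CMW,EW}. Duch, Gubinelli and Rinaldi~\cite{DGR} proved tightness of the lattice measures on $\R^3$, and thereby constructed the model along subsequences.

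On the perturbative side, Berglund, Klose and Tapia~\cite{BKT} showed that for all $d<4$, BPHZ renormalisation amounts to a Wick map sending $e^{-\alpha X}$ to $e^{-\alpha X-\beta Y}$, where $X$ and $Y$ are the integrated fourth and second Wick powers. They deduced that each term in the expansion of the logarithm of the partition function is bounded in the cut-off. Bruned, Laubie and Minguella~\cite{BLM} have since identified BPHZ renormalisation with the formal solution of Polchinski's equation for general interactions. These are statements on formal series. For $d=3$, Berglund and Klose~\cite{BK} obtained remainder bounds under a moment assumption. To our knowledge, the series was not known to be Borel summable for any $d\in(3,4)$, or even to be asymptotic throughout this range.

In this work, we show that the series of~\cite{BKT} determines the model for all $3\le d<4$. Our main result, Theorem~\ref{thm:main}, gives convergence of the partition function, factorial remainder bounds in a sector of optimal opening, and the exact radius of convergence of the Borel transform. Corollary~\ref{cor:measure} gives convergence of the Gibbs measures for every positive coupling constant.

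Several ingredients of the proof are known. Flow equations go back to Polchinski~\cite{Pol}, and were used by Keller~\cite{Keller} to bound perturbative coefficients factorially. Working with an approximate solution of the flow equation is an idea of~\cite{DGR,GM}, and the probabilistic reading of the flow is explained in~\cite{BG,BBD}. Scale-dependent thresholds for large fields, and complex small-field domains, are standard in the renormalisation group~\cite{BCG,GK}. The new ingredient is the treatment of large fields. We modify the perturbative potential pointwise beyond a threshold that grows with the scale. The motion of the threshold produces a positive term in Polchinski's equation, and this term dominates the errors caused by the modification, also for complex couplings. A maximum principle then replaces the phase-cell expansion.

The paper is organised as follows. Section~\ref{sec:results} defines the model and states the results. Section~\ref{sec:flow} bounds the perturbative effective potential to all orders. Section~\ref{sec:barrier} constructs the barrier, and Section~\ref{sec:large} computes the growth of the coefficients. The proofs are completed in Section~\ref{sec:proof}.

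\section{Main result}\label{sec:results}

\subsection{The $\Phi^4_d$ model}

Fix $3\le d<4$ and $m>0$, and let $\T^3=\R^3/\mathbb Z^3$. We set
\[
 \eps=4-d\;,\qquad s=\frac{7-d}4\;,\qquad \kappa=\frac{d-1}4\;,
\]
so that $3-2s=2\kappa$, $2s=2\kappa+\eps$ and $4\kappa=3-\eps$. The exponent $s$ is the one used in~\cite{BKT}, and it runs through the whole subcritical range $(3/4,1]$. We identify Fourier multipliers with their kernels and with their symbols, which are evaluated at $p\in2\pi\mathbb Z^3$. The pairing $\la f,g\ra=\int_{\T^3}fg$ is always bilinear.

Let $\varrho:\R^3\to[0,1]$ be smooth, even, compactly supported and equal to $1$ near the origin. For $N\ge1$, let $\phi$ be the centred Gaussian field with covariance
\[
 G^N(p)=\varrho(p/N)G(p)\;,\qquad G(p)=(m^2+|p|^2)^{-s}\;.
\]
Write $X=\int{:}\phi^4{:}$ and $Y=\int{:}\phi^2{:}$ for its integrated Wick powers. For $\re\alpha>0$ and a complex trigonometric polynomial $f$, define
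\[
 \cZ_N(\alpha,f)=\E\bigl[e^{\la\phi,f\ra-\alpha X-\beta Y-\gamma}\bigr]\;.
\]
The partition function is $\cZ_N(\alpha,0)$. For $\alpha>0$, the Gibbs measure $\mu_{N,\alpha}$ is the probability measure with density proportional to $e^{-\alpha X-\beta Y}$ with respect to the law of $\phi$.

\subsection{BPHZ renormalisation}

The counterterms have the form given by the Wick map in~\cite[Theorem~2.5]{BKT}, namely
\[
 \beta=\sum_{n=2}^{\nm}\frac{(-\alpha)^n}{n!}\sigma_n(N)\;,\qquad
 \gamma=\sum_{n=2}^{\nv}\frac{(-\alpha)^n}{n!}\gamma_n(N)\;,\qquad
 \nm=\Bigl\lfloor\frac2\eps\Bigr\rfloor\;,\quad \nv=\Bigl\lfloor\frac d\eps\Bigr\rfloor\;.
\]
We specify the coefficients by the BPHZ normalisation conditions: as formal series in $\alpha$,
\begin{equation}\label{eq:BPHZ}
 \log\cZ_N(\alpha,0)=O(\alpha^{\nv+1})\;,\qquad
 \E^{\mu_{N,\alpha}}\bigl[\la\phi,1\ra^2\bigr]=m^{-2s}+O(\alpha^{\nm+1})\;.
\end{equation}
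In other words, the renormalised vacuum diagrams, and the renormalised two-point diagrams at zero momentum, sum to zero at each order where a subtraction is made (compare~\cite[Lemma~2.4]{BKT}). These conditions determine $\sigma_n$ and $\gamma_n$ recursively. For instance, $\sigma_2=96\int G^N(x)^3dx$ and $\gamma_2=24\int G^N(x)^4dx$.

Let $\sum_{n\ge0}c_{n,N}(f)\alpha^n$ be the formal expansion of $\log\cZ_N(\alpha,f)$. For $f=0$, this is the cumulant expansion considered in~\cite[Corollary~2.6]{BKT}.

\subsection{Main result}

Let $\mathbb S$ be the sector $\{|\arg\alpha|<3\pi/2\}$ on the Riemann surface of the logarithm. Rotating the contour of integration continues $\cZ_N(\cdot,f)$ holomorphically to $\mathbb S$, see Section~\ref{ssec:rotation}. The \emph{instanton action} is
\[
 S=\inf_{\phi\ne0}\frac{\la\phi,G^{-1}\phi\ra^2}{16\int\phi^4}\;,
\]
where $\phi$ runs over real trigonometric polynomials. It is positive by Sobolev's inequality.

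\begin{theorem}[Main result]\label{thm:main}
Let $3\le d<4$, and let $f$ be a trigonometric polynomial.
\begin{enumerate}
\item As $N\to\infty$, $\cZ_N(\cdot,f)$ converges locally uniformly on $\mathbb S$ to a holomorphic function $\cZ_\infty(\cdot,f)$, and $c_{n,N}(f)$ converges to a limit $c_{n,\infty}(f)$. The limits do not depend on $\varrho$, and $\cZ_\infty(\alpha,0)>0$ for all $\alpha>0$.
\item For every $\Theta<3\pi/2$ there are $\alpha_0,C>0$ such that $\cZ_N(\alpha,f)\neq0$ and
\begin{equation}\label{eq:Gevrey}
 \Bigl|\log\cZ_N(\alpha,f)-\sum_{n<j}c_{n,N}(f)\alpha^n\Bigr|\le C^jj!\,|\alpha|^j
\end{equation}
whenever $|\alpha|\le\alpha_0$, $|\arg\alpha|\le\Theta$, $j\ge1$ and $1\le N\le\infty$. The Borel transform $\cB_f(u)=\sum_nc_{n,\infty}(f)u^n/n!$ converges near $0$ and continues holomorphically to $\C\setminus(-\infty,0)$. For all small $\alpha>0$,
\[
 \log\cZ_\infty(\alpha,f)=\frac1\alpha\int_0^\infty e^{-u/\alpha}\cB_f(u)\,du\;.
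\]
\item The radius of convergence of $\cB_0$ is exactly $S$. Thus $\cB_0$ is holomorphic in $\C\setminus(-\infty,-S]$ and singular at $-S$. The coefficients $z_n$ of the expansion of $\cZ_\infty(\alpha,0)$ satisfy
\begin{equation}\label{eq:Lipatov}
 \lim_{n\to\infty}\Bigl(\frac{(-1)^nz_n}{n!}\Bigr)^{1/n}=\frac1S\;.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:measure}
For every $\alpha>0$, the measures $\mu_{N,\alpha}$ converge weakly on $H^{-9}(\T^3)$ to a limit that does not depend on $\varrho$. For small $\alpha$, the joint cumulants of its Fourier modes are the Borel sums of their perturbation series.
\end{corollary}

\begin{remark}\label{rem:sharp}
By part~3, the series diverges and the factor $j!$ in~\eqref{eq:Gevrey} cannot be replaced by a lower power of $j!$. The condition $\Theta<3\pi/2$ is optimal as well: for $f=0$ and $N=\infty$, no bound~\eqref{eq:Gevrey} holds uniformly on $\mathbb S\cap\{|\alpha|\le\alpha_0\}$.
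\end{remark}

\begin{remark}
As in~\cite{BKT}, the volume is fixed, and we make no claim on the infinite-volume limit. Our cut-off is smooth, whereas the one in~\cite{BKT} is sharp. Smoothness is needed for the kernel bounds~\eqref{eq:kernel}.
\end{remark}

\subsection{Structure of the proof}

We integrate out the field scale by scale. At each scale, the formal effective potential is truncated at an order $K$, which is eventually taken proportional to $1/|\alpha|$. Proposition~\ref{prop:coeff} shows that the truncation solves Polchinski's equation up to an exponentially small error on small fields. Proposition~\ref{prop:barrier} extends its real part to a barrier on all complex fields. This yields an upper bound on the partition function (Proposition~\ref{prop:upper}), which a stopping-time argument turns into an approximation with error $e^{-cK}$ (Proposition~\ref{prop:two}). Convergence in $N$ then follows from uniqueness of Borel sums. We will use the following classical result.

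\begin{theorem}[Nevanlinna--Sokal~\cite{Sokal}]\label{thm:NS}
Let $F$ be holomorphic in the disc $\{\re(1/\alpha)>1/\alpha_0\}$, and assume that $|F(\alpha)-\sum_{n<j}a_n\alpha^n|\le C^jj!|\alpha|^j$ there for all $j\ge1$. Then $\cB(u)=\sum a_nu^n/n!$ converges near $0$ and continues holomorphically to a neighbourhood of $[0,\infty)$. Moreover, $F(\alpha)=\alpha^{-1}\int_0^\infty e^{-u/\alpha}\cB(u)\,du$ in the disc.
\end{theorem}

\section{The effective potential}\label{sec:flow}

In this section, we introduce the flow and bound its formal solution to all orders. Unless stated otherwise, constants $C,c>0$ depend only on $d$, $m$, $\varrho$, $\Theta$ and the number $L$ below. In particular, they do not depend on $N$.

\subsection{Scale decomposition}

Fix a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$, and a number $L\ge1$. Write $\la p\ra=(1+|p|^2)^{1/2}$. For $t\ge0$, let $E_t$ be the space of complex trigonometric polynomials with frequencies $\la p\ra\le Le^t$, and set
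\[
 G_t(p)=\chi(e^{-t}\la p\ra)G^N(p)\;,\qquad J_t(p)=\chi\bigl(e^{-t}\la p\ra/(4L)\bigr)\;.
\]
Then $G_0=0$, and $G_T=G^N$ for every sufficiently large $T$. From now on, $T$ denotes any such time. The derivative $\dot G_t$ is a non-negative operator with range in $E_t$. The operator $J_t$ has range in $E_{t+2}$, and on $E_t$ we have $J_t=\id$ and $\dot J_t=0$.

The symbol of $\dot G_t$ is supported in $\{e^t/2\le\la p\ra\le e^t\}$, and its derivatives of order $j$ are $O(e^{-(2s+j)t})$, uniformly in $N$. By Poisson summation,
\begin{equation}\label{eq:kernel}
 \sup_x|\dot G_t(x)|\le Ce^{2\kappa t}\;,\qquad
 \int(1+e^t|x|)^2|\dot G_t(x)|\,dx\le Ce^{-2st}\;,
\end{equation}
where $|x|$ is the distance to $0$ on the torus. In the same way, $J_t$ and $\dot J_t$ are bounded on all $L^q$, uniformly in $t$. Bernstein's inequality $\|\zeta\|_\infty\le Ce^{3t/q}\|\zeta\|_q$ holds on $E_t$. Hence a real centred Gaussian field $\zeta\in E_t$ with pointwise variance $O(e^{2\kappa t})$ satisfies
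\begin{equation}\label{eq:Gauss}
 \bigl(\E\|\zeta\|_\infty^q\bigr)^{1/q}\le C\sqrt q\,e^{\kappa t+3t/q}\qquad(q\ge2)\;.
\end{equation}
For a functional $F$ of the field, we write $\Delta_tF=\E\,D^2F[\zeta,\zeta]$, where $\zeta$ is the \emph{real} centred Gaussian field with covariance $\dot G_t$.

\subsection{Complex coupling constants}\label{ssec:rotation}

We regard $\Vb=\alpha X+\beta Y+\gamma$ as a function of a complex trigonometric polynomial. It has the form $\alpha\int\phi^4+b\int\phi^2+b'$, where $b$ and $b'$ are polynomials in $\alpha$ of degrees at most $\nm$ and $\nv$. For a finite-rank covariance $\Gamma$ and $|\theta|<\pi/4$, put
\[
 \E^\theta_\Gamma F=\frac{e^{-iD\theta}}{(2\pi)^{D/2}}\int_{\R^D}F\bigl(e^{-i\theta}\Gamma^{1/2}\xi\bigr)\exp\bigl(-\tfrac12e^{-2i\theta}|\xi|^2\bigr)\,d\xi\;.
\]
Here $\R^D$ is a space of real trigonometric polynomials containing the range of $\Gamma$, with the $L^2$ norm. Its choice does not affect the value. For $|\arg\alpha-4\theta|<\pi/2$, define
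\begin{equation}\label{eq:Zt}
 Z_t(\phi)=\E^\theta_{G^N-G_t}\bigl[e^{-\Vb(\phi+\cdot)}\bigr]\;.
\end{equation}
This integral is holomorphic in $(\alpha,\phi,\theta)$. Rescaling $\xi$ shows that it does not depend on $\im\theta$, so it does not depend on $\theta$. For $\alpha\in\mathbb S$, the value
\[
 \theta=\tfrac16\arg\alpha
\]
is admissible, and we use it from now on. The identities
\begin{gather}
 \partial_tZ_t+\tfrac12\Delta_tZ_t=0\;,\qquad Z_T=e^{-\Vb}\;,\qquad Z_0(\phi)=\E^\theta_{G_t}\bigl[Z_t(\phi+\cdot)\bigr]\;,\label{eq:heat}\\
 \cZ_N(\alpha,f)=e^{\la f,G^Nf\ra/2}Z_0(G^Nf)\label{eq:shift}
\end{gather}
are standard for $\alpha>0$ and ordinary Gaussian integrals. Those in~\eqref{eq:heat} extend to $\mathbb S$ by the same rotation argument and analytic continuation, and~\eqref{eq:shift} provides the continuation of $\cZ_N$.

\subsection{Norms on polynomials}

Let $F$ be a translation-invariant homogeneous polynomial of degree $k\ge1$ in the field. We use the same letter for the associated symmetric multilinear form. Define
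\[
 \|F\|_t=\inf\int\bigl(1+e^t\diam\{x_1,\dots,x_k\}\bigr)^2\,|\mu|(dx)\;,
\]
where $\mu$ runs over the symmetric, translation-invariant signed measures on $(\T^3)^k$ such that $F(\phi)=\int\prod_i\phi(x_i)\,\mu(dx)$ for all $\phi\in E_{t+2}$. For $k=0$, set $\|F\|_t=|F|$. This is a seminorm, and it is non-decreasing in $t$. For quadratic $F$, let $\Loc F=F(1)\int\phi^2$, where $1$ is the constant field.

\begin{lemma}\label{lem:norms}
Let $F$ and $F'$ have degrees $k$ and $k'$.
\begin{enumerate}
\item If $\phi_i\in E_{t+2}$ and $\sum1/q_i\le1$, then $|F(\phi_1,\dots,\phi_k)|\le\|F\|_t\prod_i\|\phi_i\|_{q_i}$.
\item $\|\Delta_tF\|_t\le Ck^2e^{2\kappa t}\|F\|_t$ and $\|\la DF,\dot G_tDF'\ra\|_t\le Ckk'e^{-2st}\|F\|_t\|F'\|_t$.
\item If $k=2$, then $\|\Loc F\|_t\le\|F\|_\tau$ for all $t,\tau$, and $\|F-\Loc F\|_t\le Ce^{-2(\tau-t)}\|F\|_\tau$ for $\tau\ge t$.
\end{enumerate}
\end{lemma}

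\begin{proof}
Each one-point marginal of a translation-invariant measure is a multiple of Lebesgue measure, so part~1 is H\"older's inequality. Part~2 follows from the same fact and~\eqref{eq:kernel}, because the weight of two sets joined by an edge is at most the product of the three weights. The first claim of part~3 follows from part~1. For the second, let $\mu$ represent $F$ on $E_{\tau+2}$. Then
\[
 (F-\Loc F)(\phi)=-\frac12\int\bigl(\phi(x_1)-\phi(x_2)\bigr)^2\mu(dx)\;.
\]
If $e^t|x_1-x_2|>1$, we represent the integrand by $(\delta_{x_1}-\delta_{x_2})^{\otimes2}$. Otherwise, we represent it on $E_{t+2}$ by $(J_{t+2}(x_1-\cdot)-J_{t+2}(x_2-\cdot))^{\otimes2}$. In both cases the weighted mass at scale $t$ is at most $Ce^{2t}|x_1-x_2|^2\le Ce^{-2(\tau-t)}(1+e^\tau|x_1-x_2|)^2$.
\end{proof}

\subsection{Bounds to all orders}

Let $\sum_{n\ge1}\alpha^nV^n_t$ be the formal expansion of $-\log Z_t$. By~\eqref{eq:heat},
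\begin{equation}\label{eq:flow}
 -\partial_tV_t^n=\Gamma^n_t:=\frac12\Delta_tV^n_t-\frac12\sum_{n_1+n_2=n}\la DV_t^{n_1},\dot G_tDV_t^{n_2}\ra\;.
\end{equation}
By induction, $V_t^n$ is a real, even, translation-invariant polynomial of degree at most $2n+2$. We denote its part of degree $k$ by $V_t^{n,k}$, and similarly for $\Gamma^n_t$. Note that $V^{1,4}_t=\int\phi^4$ for all $t$. By~\eqref{eq:shift}, the conditions~\eqref{eq:BPHZ} read
\begin{equation}\label{eq:bc}
 V_0^{n,0}=0\quad(n\le\nv)\;,\qquad \Loc V_0^{n,2}=0\quad(n\le\nm)\;.
\end{equation}

Since $\nv\eps>4-2\eps\ge4\kappa$, we can fix $\delta$ with
\[
 \frac{4\kappa}{\nv}<\delta<\min\Bigl\{\eps,\frac{4\kappa}{\nv-1}\Bigr\}\;,\qquad\text{and set}\quad \omega(n,k)=(4-k)\kappa-(n-1)\delta\;.
\]
As $\nv\in\{2\nm-1,2\nm\}$, we also have $(\nm-1)\delta<2\kappa<\nm\delta$. Therefore $\omega(n,k)>0$ exactly for the pairs $(n,k)$ occurring in~\eqref{eq:bc}, and $|\omega(n,k)|\ge cn$ unless $(n,k)=(1,4)$.

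\begin{proposition}\label{prop:coeff}
There is a constant $B$ such that, with $\ell=n+1-k/2$,
\begin{equation}\label{eq:coeff}
 \|V_t^{n,k}\|_t\le B^{n-1+\ell}\,n^{\ell-3}\,e^{\omega(n,k)t}
\end{equation}
for all $n$, $k$, $N$ and $t\ge0$. As $N\to\infty$, $V_t^{n,k}$ converges on $E_{t+2}$ to a limit that does not depend on $\varrho$.
\end{proposition}

\begin{proof}
We use induction on $n$ and, for fixed $n$, on $\ell$. The case $(n,k)=(1,4)$ is clear. In the other cases, we apply Lemma~\ref{lem:norms} to~\eqref{eq:flow}. The linear term has indices $(n,\ell-1)$, and $\omega(n,k+2)+2\kappa=\omega(n,k)$. In the bilinear term we have $k_1+k_2=k+2$, hence $\ell_1+\ell_2=\ell$, and
\[
 \omega(n_1,k_1)+\omega(n_2,k_2)-2s=\omega(n,k)+\delta-\eps\le\omega(n,k)\;.
\]
Since $k_i\le4n_i$, $\sum_{\ell_1+\ell_2=\ell}n_1^{\ell_1}n_2^{\ell_2}\le n^\ell$ and $\sum_{n_1+n_2=n}(n_1n_2)^{-2}\le Cn^{-2}$, we obtain
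\begin{equation}\label{eq:source}
 \|\Gamma_t^{n,k}\|_t\le CB^{n-2+\ell}n^{\ell-2}e^{\omega(n,k)t}\;,
\end{equation}
with $C$ independent of $B$. The form of $\Vb$ and~\eqref{eq:bc} give
\[
 V_t^{n,k}=\begin{cases}
 \int_t^\infty\Gamma^{n,k}_\tau\,d\tau&\text{if }\omega(n,k)<0\;,\\[2pt]
 -\int_0^t\Gamma^{n,0}_\tau\,d\tau&\text{if }k=0,\ n\le\nv\;,\\[2pt]
 -\int_0^t\Loc\Gamma^{n,2}_\tau\,d\tau+\int_t^\infty(\id-\Loc)\Gamma^{n,2}_\tau\,d\tau&\text{if }k=2,\ n\le\nm\;.
 \end{cases}
\]
We insert~\eqref{eq:source}, using part~3 of Lemma~\ref{lem:norms} and $\omega(n,2)\le2\kappa<2$ in the last case. Each integration yields a factor at most $C/n$, so that~\eqref{eq:coeff} holds if $B$ is large.

For fixed $\tau$ and large $N$, $\dot G_\tau$ depends neither on $N$ nor on $\varrho$. The last claim thus follows by the same induction and dominated convergence.
\end{proof}

\section{The barrier}\label{sec:barrier}

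This section contains the non-perturbative part of the proof. We fix $\Theta<3\pi/2$, a large constant $M$, and a large integer $K_0\ge\max\{\nv,20/\delta\}$. The constants $C,c$ do not depend on $M$ or $K_0$. We consider an integer $K$, a coupling constant $\alpha$ and a time $t_0\ge0$ satisfying
\begin{equation}\label{eq:H}
 K\ge K_0\;,\qquad|\arg\alpha|\le\Theta\;,\qquad|\alpha|K\le M^{-2}e^{\delta t_0/4}\;,
\end{equation}
and times $t\in[t_0,T]$.

\subsection{The truncated potential}

Define
\[
 V_t=\sum_{n=1}^K\alpha^nV_t^n\;,\qquad W_t=V_t-\alpha\int\phi^4\;,\qquad
 H_t=\partial_tV_t+\tfrac12\Delta_tV_t-\tfrac12\la DV_t,\dot G_tDV_t\ra\;.
\]
Note that $V_T=\Vb$ and $\partial_tW_t=\partial_tV_t$. The threshold $R_t$ for large fields, and three related quantities, are given by
\[
 \lambda_t=Ke^{\delta t/2}\;,\qquad R_t^2=M\lambda_te^{2\kappa t}\;,\qquad A_t=|\alpha|R_t^4\;,\qquad q_t=M^{-1}e^{-\delta t/4}\;.
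\]
Thus $\dot R_t=\nu R_t$ with $\nu=\kappa+\delta/4>0$. Assumption~\eqref{eq:H} implies
\begin{equation}\label{eq:small}
 e^{-2st}A_tR_t^{-2}\le|\alpha|R_t^2e^{-(2\kappa+\delta)t}\le q_t\;,\qquad A_t\le Ke^{4t}\;.
\end{equation}

\begin{lemma}\label{lem:W}
Let $C_0=2\sup_t\|J_t\|_{L^\infty\to L^\infty}$. If $\psi,f,f'\in E_{t+2}$ and $\|\psi\|_\infty\le C_0R_t$, then
\[
 |W_t(\psi)|\le\frac{CA_t}M\;,\quad|DW_t(\psi)[f]|\le\frac{CA_t}{MR_t}\|f\|_1\;,\quad
 |D^2W_t(\psi)[f,f']|\le\frac{CA_t}{MR_t^2}\|f\|_1\|f'\|_\infty\;,
\]
and $|H_t(\psi)|\le e^{-K-t}$.
\end{lemma}

\begin{proof}
Since $k-4=2(n-1)-2\ell$, \eqref{eq:coeff} and~\eqref{eq:small} give, for $n\le K$,
\[
 |\alpha|^n\|V_t^{n,k}\|_tR_t^k\le A_t(Bq_t)^{n-1}\bigl(Bne^{2\kappa t}R_t^{-2}\bigr)^\ell\le A_t(Bq_t)^{n-1}(B/M)^\ell\;.
\]
Multiplying by $C_0^k(1+k^2)\le C^n$ and summing over $(n,\ell)\ne(1,0)$ proves the bounds on $W_t$, by Lemma~\ref{lem:norms}. Likewise, $|\alpha^nDV^n_t(\psi)[f]|\le C(Cq_t)^{n-1}A_tR_t^{-1}\|f\|_1$. By~\eqref{eq:flow}, $H_t$ consists of the bilinear terms with $n_1,n_2\le K<n_1+n_2$. Hence
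\[
 |H_t(\psi)|\le Ce^{-2st}A_t^2R_t^{-2}\sum_{n>K}n(Cq_t)^{n-2}\le Ke^{4t}(Cq_t)^K\le e^{-K-t}\;.\qedhere
\]
\end{proof}

\subsection{The profile}

We write $z=Re^{-i\theta}w$ for a value of the field, where $R$ is the threshold. Then $\re(\alpha z^4)=|\alpha|R^4P(w)$, with
\[
 P(w)=\re(e^{2i\theta}w^4)\;.
\]
We will replace $P$ by a profile $u$. Differentiating $R^4u(e^{i\theta}z/R)$ with respect to $\log R$ gives $R^4\cG u$, where
\[
 \cG u=4u-w\cdot\nabla u\;.
\]
We have $\cG P=0$, and we want $\cG u$ to control all differences between $u$ and $P$. Gradients refer to $\C\simeq\R^2$. We write $\eta=\im w$, $\partial=\partial_{\re w}-i\partial_{\im w}$, $\chi_1(w)=\chi(|w|/2)$ and $h(w)=\chi_1(w)w$.

\begin{lemma}\label{lem:profile}
There exist $r\in(0,1/4)$, $a>0$ and $C^2$ functions $u=u_\lambda:\C\to\R$, differentiable and non-decreasing in $\lambda\ge1$, such that
\[
 \Phi(\eta)=a(|\eta|-2r)_+^5\;,\qquad v=u+\Phi(\eta)\;,\qquad g=\cG u+e^{-r\lambda/2}
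\]
have the following properties, uniformly in $\lambda\ge1$ and $|\theta|\le\Theta/6$.
\begin{enumerate}
\item[(a)] $\cG u\ge0$, $-C\le v\le C(1+|w|)$ and $|\nabla v|\le C$.
\item[(b)] $|u-P|\le Ce^{-r\lambda/2}$ if $|w|\le r/2$, and $P-u\ge c|w|^4\mathbf 1_{|w|\ge1}$ everywhere.
\item[(c)] $|\partial v-4e^{2i\theta}h^3|+|\Phi'(\eta)|\le Cg$ and $|\nabla^2u-(\nabla^2P)\circ h|\le C\lambda g$.
\item[(d)] $|h-w|+|h-w\cdot\nabla h|+|\nabla h-\id|+|\nabla^2h|\le Cg$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_0=\frac12\cos(\Theta/3)>0$. Choose $r$ so small that $P(w)\ge c_0|w|^4$ whenever $|w|\ge1$ and $|\eta|\le3r$. The function $u^0=\chi_1P+(1-\chi_1)c_0|w|-\Phi(\eta)$ satisfies
\[
 \cG u^0=(-w\cdot\nabla\chi_1)(P-c_0|w|)+3c_0(1-\chi_1)|w|+a(|\eta|-2r)_+^4(|\eta|+8r)\;.
\]
The first term is bounded, supported in $\{1\le|w|\le2\}$, and non-negative if $|\eta|\le3r$. If $a$ is large, half of the last term absorbs it when $|\eta|>3r$. Therefore
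\[
 \cG u^0\ge3c_0(1-\chi_1)|w|+r|\Phi'(\eta)|\;.
\]

This lower bound vanishes at some points where $u^0$ starts to differ from $P$, so we add a transition layer. The function $\Sigma(x)=\lambda^{-1}\log(1+e^{\lambda x})$ is non-increasing in $\lambda$, being the logarithm of an $\ell^\lambda$ norm. It satisfies $0<\Sigma'<1$ and $0<\Sigma''\le\lambda\Sigma'$. Moreover, $\Sigma'\ge1/2$ for $x\ge0$, and $\Sigma\le2\Sigma'\le2e^{\lambda x}$ for $x\le0$. Set
\[
 u=u^0-c_1\chi(|w|/4)\,|w|^4\,\Sigma(|w|-r)\;.
\]
The layer contributes $c_1|w|^5\Sigma'(|w|-r)$ to $\cG u$ on $\{|w|\le2\}$, and $O(c_1)$ elsewhere. For small $c_1>0$, we get
\begin{equation}\label{eq:gain}
 \cG u=c_1|w|^5\Sigma'(|w|-r)\quad(|w|\le r)\;,\qquad
 \cG u\ge c\bigl(1+|w|+|\Phi'(\eta)|\bigr)\quad(|w|\ge r)\;.
\end{equation}
Property~(a) and the first part of~(b) are now clear. For $|w|\ge r$, (c) and~(d) follow from~\eqref{eq:gain}, since $|\nabla^2v|\le C\lambda$ and $|\Phi''|\le C(1+|\Phi'|)$. For $|w|\le r$, we have $h=w$, $\Phi=0$ and $u-P=-c_1|w|^4\Sigma(|w|-r)$. The first and second derivatives of this difference are bounded by $C\Sigma'$ and $C\lambda\Sigma'$. Here $\Sigma'\le C\cG u$ if $|w|\ge r/2$, and $\Sigma'\le e^{-r\lambda/2}$ otherwise. This proves~(c) and~(d). Finally, $P-u\ge0$ near the origin, and
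\[
 \frac d{d\tau}\bigl[\tau^{-4}(P-u)(\tau w)\bigr]=\tau^{-5}(\cG u)(\tau w)\;.
\]
Integrating along rays and using~\eqref{eq:gain} gives the second part of~(b).
\end{proof}

\subsection{The differential inequality}

For a complex trigonometric polynomial $\phi$, set
\[
 w=e^{i\theta}\phi/R_t\;,\qquad\tilde\phi=R_th(\phi/R_t)=R_te^{-i\theta}h(w)\;,\qquad\psi=J_t\tilde\phi\;.
\]
Then $\psi\in E_{t+2}$ and $\|\psi\|_\infty\le C_0R_t$, however large $\phi$ is. The \emph{barrier} is
\[
 U_t(\phi)=A_t\int u_{\lambda_t}(w(x))\,dx+\re W_t(\psi)\;.
\]
For a real-valued functional $U$, define $\partial U$ by $\la\partial U,f\ra=DU[f]-iDU[if]$ for real $f$, and let
\[
 \cL U=\partial_tU+\tfrac12\Delta_tU-\tfrac12\re\la\partial U,\dot G_t\partial U\ra\;.
\]
If $U$ is the real part of a holomorphic functional, then $\partial U$ is the derivative of that functional. In particular, $\cL\re V_t=\re H_t$.

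\begin{proposition}\label{prop:barrier}
We have $\cL U_t\ge-Ce^{-cK-t}$ on $E_t$, and $U_T\le\re\Vb$ on $E_T$.
\end{proposition}

\begin{proof}
Fix $\phi\in E_t$, drop the index $t$, and let $\cI=\int g(w(x))\,dx$. We compare each term of $\cL U(\phi)$ with the corresponding term of $\re H(\psi)$. Since $\psi-\phi=J(\tilde\phi-\phi)$, property~(d) gives
\begin{equation}\label{eq:L1}
 \|\tilde\phi-\phi\|_1+\|\psi-\tilde\phi\|_1\le CR\cI\;.
\end{equation}

\emph{Time derivative.} As $\dot J\phi=0$, we have $\partial_t\psi=\dot J(\tilde\phi-\phi)+J\partial_t\tilde\phi$. Hence $\|\partial_t\psi\|_1\le CR\cI$ by~(d). Using monotonicity in $\lambda$ and Lemma~\ref{lem:W}, we find
\begin{equation}\label{eq:dt}
 \partial_tU\ge\nu A\bigl(\cI-e^{-r\lambda/2}\bigr)+\re(\partial_tV)(\psi)-CA\cI/M\;.
\end{equation}

\emph{Second derivative.} Let $\zeta$ be real with covariance $\dot G$. By~\eqref{eq:kernel}, and by~\eqref{eq:Gauss} with $q=12/\delta$,
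\[
 \E\zeta(x)^2\le CR^2/(M\lambda)\;,\qquad\E\|\zeta\|_\infty^2\le CR^2/M\;.
\]
The local part of $U$ contributes $AR^{-2}\,\E\zeta(0)^2\int\nabla^2u(w)[e^{i\theta},e^{i\theta}]$ to $\Delta_tU$. By~(c) and~\eqref{eq:L1}, this equals
\[
 12\,\E\zeta(0)^2\re\Bigl(\alpha\int\psi^2\Bigr)+O(A\cI/M)\;.
\]
Let $\psi'$ and $\psi''$ be the first two derivatives of $\psi$ in the direction $\zeta$. Since $J\zeta=\zeta$, (d) implies
\[
 \|\psi'-\zeta\|_1\le C\cI\|\zeta\|_\infty\;,\qquad\|\psi'+\zeta\|_\infty\le C\|\zeta\|_\infty\;,\qquad\|\psi''\|_1\le CR^{-1}\cI\|\zeta\|_\infty^2\;.
\]
The second derivative of $\phi\mapsto W(\psi)$ in the direction $\zeta$ is
\[
 D^2W(\psi)[\zeta,\zeta]+D^2W(\psi)[\psi'-\zeta,\psi'+\zeta]+DW(\psi)[\psi'']\;.
\]
Bounding the last two terms with Lemma~\ref{lem:W}, we obtain
\begin{equation}\label{eq:Lap}
 \bigl|\Delta_tU-\re(\Delta_tV)(\psi)\bigr|\le CA\cI/M\;.
\end{equation}

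\emph{Quadratic term.} Write $DW(\psi)[Jf]=\la F_W,f\ra$, so that $\|F_W\|_\infty\le CA/(MR)$. The function $F=4\alpha\psi^3+F_W$ represents $DV(\psi)$ on $E_t$. By the chain rule, $\partial U=F+F_1+ie^{i\theta}F_2$, where
\begin{align*}
 F_1&=AR^{-1}e^{i\theta}\bigl(\partial v(w)-4e^{2i\theta}h(w)^3\bigr)+4\alpha(\tilde\phi^3-\psi^3)+O\bigl(|F_W|\,|\nabla h(w)-\id|\bigr)\;,\\
 F_2&=AR^{-1}\Phi'(\im w)\;.
\end{align*}
Properties (a), (c), (d) and~\eqref{eq:L1} yield
\[
 \|F\|_\infty+\|F_1\|_\infty\le CA/R\;,\qquad\|F_1\|_1+\|F_2\|_1\le CA\cI/R\;.
\]
The function $F_2$ has no uniform bound, but it is real. Its square therefore contributes $-\cos(2\theta)\la F_2,\dot GF_2\ra\le0$ to $\re\la\partial U,\dot G\partial U\ra$. Each remaining term other than $\la F,\dot GF\ra$ pairs an $L^\infty$ bound with an $L^1$ bound. By~\eqref{eq:kernel} and~\eqref{eq:small},
\begin{equation}\label{eq:quad}
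 \re\la\partial U,\dot G\partial U\ra\le\re\la DV,\dot GDV\ra(\psi)+CA\cI/M\;.
\end{equation}

Combining~\eqref{eq:dt}, \eqref{eq:Lap} and~\eqref{eq:quad}, we arrive at
\[
 \cL U\ge\re H(\psi)+(\nu-C/M)A\cI-\nu Ae^{-r\lambda/2}\;.
\]
The middle term is non-negative for large $M$. By~\eqref{eq:small},
\begin{equation}\label{eq:tail}
 A_te^{-r\lambda_t/2}\le Ke^{4t}\exp\bigl(-\tfrac r2Ke^{\delta t/2}\bigr)\le Ce^{-cK-t}\;.
\end{equation}
Together with Lemma~\ref{lem:W}, this proves the first claim.

At $t=T$, we have $W=b\int\phi^2+b'$ with $|b|\le CA/(MR^2)$, by Lemma~\ref{lem:W}. Writing $\phi^2-\psi^2=(\phi-\psi)^2+2\psi(\phi-\psi)$, we get
\[
 |W(\phi)-W(\psi)|\le C|b|\bigl(\|\phi-\tilde\phi\|_2^2+R\|\phi-\tilde\phi\|_1\bigr)\le\frac{CA}M\int|w|^2\mathbf 1_{|w|\ge1}\;.
\]
By~(b), this is at most $A\int(P-u)(w)$ for large $M$, which is the second claim.
\end{proof}

\subsection{Comparison with the partition function}

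\begin{proposition}\label{prop:upper}
For $t\in[t_0,T]$ and $\phi\in E_t$, we have $|Z_t(\phi)|\le Ce^{-U_t(\phi)}$. In particular,
\begin{alignat}{2}
 |Z_t(\phi)e^{V_t(\phi)}|&\le C&\qquad&\text{if }\|\phi\|_\infty\le rR_t/2\;,\label{eq:up1}\\
 |Z_t(\phi)|&\le Ce^{CA_t}&&\text{if }\|\im(e^{i\theta}\phi)\|_\infty\le R_t\;.\label{eq:up2}
\end{alignat}
\end{proposition}

\begin{proof}
We first check decay at infinity. In this paragraph only, constants may depend on all parameters except $t$ and $\phi$. Write $e^{i\theta}\phi=\phi_1+i\phi_2$ with real $\phi_1,\phi_2$. For real $\zeta$, Young's inequality and $\cos2\theta>0$ give
\[
 \re\Vb(\phi+e^{-i\theta}\zeta)\ge c\|\phi_1+\zeta\|_4^4-C\|\phi_2\|_4^4-C\;.
\]
Inserting this in~\eqref{eq:Zt} yields $\log|Z_t(\phi)|\le C+C\|\phi_2\|_4^4-c\|\phi_1\|_2^2$. On the other hand, $U_t(\phi)\le C+C\|\phi\|_1-c\|\phi_2\|_5^5$ by~(a). Thus $|Z_t|e^{U_t}\to0$ as $\phi\to\infty$ in $E_T$, uniformly in $t$.

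By Proposition~\ref{prop:barrier}, we can choose $\epsilon_t=Ce^{-cK-t}$ such that $\cL U_t>-\epsilon_t$ on $E_t$. Suppose that $|Z_t(\phi)|\exp(U_t(\phi)-\int_t^T\epsilon_\tau d\tau)$ exceeds $1$ somewhere on the closed set $\{t_0\le t\le T,\ \phi\in E_t\}$. Then it attains its maximum at some point $(t,\phi)$, and $t<T$ by the terminal inequality. Near this point, $\mathcal V=-\log Z$ is holomorphic in the field, and $\cL\re\mathcal V=0$ by~\eqref{eq:heat}. The spaces $E_t$ increase with $t$ and contain the range of $\dot G_t$. Maximality therefore implies
\[
 \partial_tU+\epsilon_t\le\partial_t\re\mathcal V\;,\qquad\partial U=D\mathcal V\text{ on }E_t\;,\qquad\Delta_tU\le\Delta_t\re\mathcal V\;.
\]
It follows that $\cL U\le-\epsilon_t$, a contradiction. This proves the first bound.

If $\|\phi\|_\infty\le rR_t/2$, then $\psi=\phi$, and $|U_t-\re V_t|\le C$ by~(b) and~\eqref{eq:tail}. If $|\im w|\le1$ everywhere, then $U_t\ge-CA_t$ by~(a) and Lemma~\ref{lem:W}.
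\end{proof}

\begin{proposition}\label{prop:two}
If $\phi\in E_{t_0}$ and $\|\phi\|_\infty\le rR_{t_0}/8$, then $|Z_{t_0}(\phi)e^{V_{t_0}(\phi)}-1|\le Ce^{-K}$.
\end{proposition}

\begin{proof}
The function $\mathcal R_t=Z_te^{V_t}$ is holomorphic in the field and satisfies
\[
 \partial_t\mathcal R+\tfrac12\Delta_t\mathcal R-\la DV,\dot G_tD\mathcal R\ra=H\mathcal R\;,\qquad\mathcal R_T=1\;.
\]
Let $(\zeta_t)_{t\ge t_0}$ be the continuous real centred Gaussian process with independent increments and covariance $G_t-G_{t_0}$. Solve the finite-dimensional equation
\[
 \phi_t=\phi+\zeta_t-\int_{t_0}^t\dot G_{t'}DV_{t'}(\phi_{t'})\,dt'
\]
up to the first time $\tau$ at which $\|\phi_t\|_\infty=rR_t/2$ or $t=T$. Note that $\phi_t\in E_t$. It\^o's formula, \eqref{eq:up1} and Lemma~\ref{lem:W} give
\[
 |\mathcal R_{t_0}(\phi)-1|\le C\,\mathbb P(\tau<T)+Ce^{-K}\;.
\]
Before time $\tau$, the drift has supremum norm at most $Ce^{-2st}A_t/R_t\le CR_t/M$. Its integral is thus at most $rR_t/8$ for large $M$. Hence $\tau<T$ requires $\|\zeta_t\|_\infty\ge rR_t/4$ for some $t$. We apply Doob's inequality on each interval $[j,j+1]$, and~\eqref{eq:Gauss} with $q=K$, to obtain
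\[
 \mathbb P(\tau<T)\le\sum_{j\ge0}\Bigl(\frac{C\sqrt K\,e^{\kappa j+3j/K}}{R_j}\Bigr)^K
 =\Bigl(\frac C{\sqrt M}\Bigr)^K\sum_{j\ge0}e^{3j-K\delta j/4}\le Ce^{-K}\;.\qedhere
\]
\end{proof}

\section{Large orders}\label{sec:large}

In this section, $f=0$ and $N=\infty$, and $V_t^n$ denotes the limit given by Proposition~\ref{prop:coeff}. We determine the growth of the coefficients of the formal series $\sum z_n\alpha^n=\exp(-\sum\alpha^nV_0^n(0))$. The main point is to exclude cancellations, for which we use a saddle-point estimate.

\begin{lemma}\label{lem:saddle}
Let $F$ be holomorphic near $\{|z|\le2\}$ and real on the real axis, with $|F(z)-z|\le\tau$ on that disc. If $\tau$ is small and $n$ is large, then the coefficient of $z^n$ in $e^{nF}$ is positive and equals $e^{n+O(\tau n)+O(\log n)}$. The thresholds and implied constants are absolute.
\end{lemma}

\begin{proof}
By Cauchy's estimates, there is a real $x=1+O(\tau)$ with $xF'(x)=1$. The coefficient equals
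\[
 \frac{e^{nF(x)}}{2\pi x^n}\int_{-\pi}^\pi e^{n\Psi(\vartheta)}d\vartheta\;,\qquad\Psi(\vartheta)=F(xe^{i\vartheta})-F(x)-i\vartheta\;.
\]
We have $\Psi(0)=\Psi'(0)=0$, and $\Psi(\vartheta)=e^{i\vartheta}-1-i\vartheta+O(\tau\vartheta^2)$. So $\re\Psi\le-c\vartheta^2$. Also, $\Psi''(0)=-1+O(\tau)$ is real and $\Psi'''$ is bounded. By Laplace's method, the integral, which is real, is asymptotic to $(2\pi/(n|\Psi''(0)|))^{1/2}$, uniformly in $F$.
\end{proof}

\begin{proposition}\label{prop:large}
Relation~\eqref{eq:Lipatov} holds, and $\limsup_n|V_0^n(0)/n!|^{1/n}=1/S$.
\end{proposition}

\begin{proof}
Fix a large $\Lambda$, and then a large $t$. We write $C(t)$ for constants that may depend on both. Let $\phi=G_t^{1/2}\xi$, where $\xi$ is a standard Gaussian vector in the real part of $E_t$. Put
\[
 Q=\int\phi^4\;,\qquad y=n+|\xi|^2\;,\qquad S_t=\inf_{\xi\ne0}\frac{|\xi|^4}{16Q}\;.
\]
Then $\|\phi\|_\infty\le Ce^{\kappa t}|\xi|$, $S_t\ge S$, and $S_t\to S$ as $t\to\infty$. The last identity in~\eqref{eq:heat}, read as an identity of formal series, passes to the limit $N\to\infty$. It gives $(-1)^nz_n=\E\,p_n$, where $p_n$ is the coefficient of $z^n$ in $e^{F(z)}$ and
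\[
 F(z)=-\sum_{j=1}^n(-z)^jV_t^j(\phi)\;.
\]

\emph{Approximation of $F$.} Let $j\le n$. By Lemma~\ref{lem:norms} and~\eqref{eq:coeff},
\begin{alignat*}{2}
 |V_t^{j,k}(\phi)|&\le\|V_t^{j,k}\|_t\,Q\,\|\phi\|_\infty^{k-4}\le C^je^{-(j-1)\delta t}y^{j+1}&\qquad&(k\ge4)\;,\\
 |V_t^{j,k}(\phi)|&\le\|V_t^{j,k}\|_t\,\|\phi\|_\infty^k\le C^je^{4\kappa t-(j-1)\delta t}y^j&&(k\le2)\;.
\end{alignat*}
Summing, and setting $\tau=C\Lambda^2e^{-\delta t}$, we obtain
\begin{equation}\label{eq:Fapprox}
 |F(z)-zQ|\le\tau y+C(t)\qquad\text{if }|z|y\le\Lambda\;.
\end{equation}

\emph{Main contribution.} Let $\Omega=\{Q\ge2ny/\Lambda,\ y\le\Lambda n\}$. On $\Omega$, Lemma~\ref{lem:saddle} applies to $F(nz/Q)/n$ for large $n$, with $2\tau\Lambda$ in place of $\tau$. Thus
\begin{equation}\label{eq:pn}
 p_n=(eQ/n)^ne^{O(\tau\Lambda n)+O(\log n)}>0\qquad\text{on }\Omega\;.
\end{equation}
In polar coordinates, we have $\E|\xi|^{4n}=(4n/e)^{2n}e^{o(n)}$, while the $L^n$ norm of $Q$ on the unit sphere tends to $1/(16S_t)$. Therefore
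\begin{equation}\label{eq:polar}
 \E(eQ/n)^n=\bigl(n/(eS_t)\bigr)^ne^{o(n)}\;.
\end{equation}

\emph{Remaining contribution.} Cauchy's estimate on the circle of radius $\min\{n/Q,\Lambda/y\}$ and~\eqref{eq:Fapprox} give $|p_n|\le C(t)e^{\tau y}(e\max\{Q/n,y/\Lambda\})^n$. We may assume $\tau\le1/8$. Since $Q\le Cy^2$, outside $\Omega$ we have
\[
 |p_n|+(eQ/n)^n\le C(t)e^{y/8}\Bigl[(2ey/\Lambda)^n+(Cy^2/n)^ne^{(y-\Lambda n)/8}\Bigr]\;.
\]
We use $y^j\le(8j)^je^{y/8}$ for $j\in\{n,2n\}$, and $\E e^{3y/8}=C(t)e^{3n/8}$. The expectation of the right-hand side is then at most $C(t)(Cn/\Lambda)^n$, with $C$ independent of $t$ and $\Lambda$. For large $\Lambda$ and small $\tau\Lambda$, this is negligible compared with~\eqref{eq:pn}--\eqref{eq:polar}. Hence
\[
 (-1)^nz_n=n!\,S_t^{-n}e^{O(\tau\Lambda n)+o(n)}\;.
\]
Letting $n\to\infty$ and then $t\to\infty$ proves~\eqref{eq:Lipatov}.

\emph{The logarithm.} Iterating the bound $\sum_{i=1}^{n-1}i!(n-i)!\le C(n-1)!$ gives
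\[
 \sum_{\substack{n_1+\dots+n_j=n\\n_i\ge1}}n_1!\cdots n_j!\le C^j(n-j+1)!\le C^j\,n!/j!\;.
\]
So for any $x>0$, the series without constant term and with coefficients $O(n!x^n)$ form a class stable under $\exp(\cdot)-1$ and $\log(1+\cdot)$. This proves the second claim.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

We now combine the previous sections. Given $f$, choose $L$ such that $f\in E_0$, and set $\varphi=G^Nf$. Constants may now depend on $f$, but they are uniform for $f$ in bounded subsets of $E_0$.

\subsection{Remainder bounds}\label{ssec:remainder}

By~\eqref{eq:shift}, $c_{0,N}(f)=\frac12\la f,G^Nf\ra$ and $c_{n,N}(f)=-V_0^n(\varphi)$ for $n\ge1$. Proposition~\ref{prop:coeff} shows that these coefficients have limits independent of $\varrho$, and that $|c_{n,N}(f)|\le C_1^nn!$ for $n\ge1$ and some $C_1$.

Fix $\Theta$, and let $x=\min\{M^{-2},1/(2C_1)\}$. For small $|\alpha|$ with $|\arg\alpha|\le\Theta$, take $K=\lfloor x/|\alpha|\rfloor$ and $t_0=0$. Then~\eqref{eq:H} holds and $\|\varphi\|_\infty\le rR_0/8$. The terms $C_1^nn!|\alpha|^n$ decrease by a factor at least $2$ at each step up to $n=K$, so $V_0(\varphi)=O(\alpha)$. By Proposition~\ref{prop:two}, $Z_0(\varphi)$ is close to $1$, uniformly in $N$. Taking its principal logarithm, we get
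\[
 \log\cZ_N(\alpha,f)=\sum_{n=0}^Kc_{n,N}(f)\alpha^n+O(e^{-x/|\alpha|})\;.
\]
For every $j$, we have $e^{-x/|\alpha|}\le j!(|\alpha|/x)^j$. If $j\le K$, the terms with $j\le n\le K$ sum to at most $2C_1^jj!|\alpha|^j$. If $j>K$, then $j|\alpha|/x\ge1$, and the terms with $K<n<j$ sum to at most $j(j|\alpha|/x)^j\le C^jj!|\alpha|^j$. This proves~\eqref{eq:Gevrey} for finite $N$.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\alpha$ range over a compact subset of $\mathbb S$. Take $K=K_0$, and $t_0$ so large that~\eqref{eq:H} holds and $\|\varphi\|_\infty\le R_{t_0}$. In the identity $Z_0(\varphi)=\E^\theta_{G_{t_0}}[Z_{t_0}(\varphi+\cdot)]$, the integration does not change $\im(e^{i\theta}\varphi)$. Hence~\eqref{eq:up2} gives
\[
 |Z_0(\varphi)|\le C(\cos2\theta)^{-\dim E_{t_0}/2}e^{CA_{t_0}}\;,
\]
uniformly in $N$. By Montel's theorem, the functions $\cZ_N(\cdot,f)$ form a normal family on $\mathbb S$.

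Any limit point as $N\to\infty$ satisfies~\eqref{eq:Gevrey} with the coefficients $c_{n,\infty}(f)$. By Theorem~\ref{thm:NS}, these coefficients determine it on a disc, and hence on $\mathbb S$. So $\cZ_N(\cdot,f)$ converges, and the limit does not depend on $\varrho$.

For $\alpha>0$, choose $K$ so large that the error in Proposition~\ref{prop:two} is at most $1/2$ and $rR_0/8\ge1$. Then choose $t_0$ such that~\eqref{eq:H} holds. On real fields, $Z_{t_0}$ is positive, and it is at least $\frac12e^{-CA_{t_0}}$ on $\{\phi\in E_{t_0}:\|\phi\|_\infty\le1\}$. This set has positive probability for the covariance $G_{t_0}$, which does not depend on $N$ when $N$ is large. By~\eqref{eq:heat}, $\cZ_\infty(\alpha,0)>0$. This completes part~1.

For $|\vartheta|<\pi$, we apply Theorem~\ref{thm:NS} to $\log\cZ_\infty(e^{i\vartheta}\alpha,f)$, using~\eqref{eq:Gevrey} with $\Theta=|\vartheta|+\pi/2$. This continues $\cB_f$ along the ray $e^{i\vartheta}\R_+$, and $\vartheta=0$ gives the Laplace representation. Part~2 follows.

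By Proposition~\ref{prop:large}, \eqref{eq:Lipatov} holds and $\cB_0$ has radius of convergence $S$. It must have a singularity on the circle $\{|u|=S\}$, and by part~2 this can only be $-S$. This proves part~3. If~\eqref{eq:Gevrey} held uniformly on $\mathbb S\cap\{|\alpha|\le\alpha_0\}$, then Theorem~\ref{thm:NS} would also apply with $\vartheta=\pi$ and continue $\cB_0$ through $-S$. This proves Remark~\ref{rem:sharp}.\qed

\subsection{Proof of Corollary~\ref{cor:measure}}

Let $\alpha>0$. The Laplace transforms $\cZ_N(\alpha,f)/\cZ_N(\alpha,0)$ converge for all trigonometric polynomials $f$. So the joint law of any finite set of Fourier modes converges, to a limit independent of $\varrho$.

To prove tightness, take $K=K_0$ and $t_0$ satisfying~\eqref{eq:H}. Let $e_p$ be a real normalised Fourier mode of frequency $p$, and $t=t_0+\log(2\la p\ra)$. The covariance $G^N-G_t$ vanishes on $e_p$. By~\eqref{eq:up2} and~\eqref{eq:small}, for all large $N$,
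\[
 \E^{\mu_{N,\alpha}}\bigl[e^{|\la\phi,e_p\ra|}\bigr]=\frac{\E^0_{G_t}\bigl[e^{|\la\cdot,e_p\ra|}Z_t\bigr]}{\cZ_N(\alpha,0)}\le e^{C\la p\ra^4}\;,
\]
where $C$ now depends on $\alpha$. Jensen's inequality gives $\E^{\mu_{N,\alpha}}|\la\phi,e_p\ra|\le C\la p\ra^4$. Thus $\E^{\mu_{N,\alpha}}\|\phi\|_{H^{-8}}$ is bounded, and the measures are tight in $H^{-9}$.

Finally, the cumulants of the limit are the derivatives of $\log\cZ_\infty(\alpha,f)$ at $f=0$. The bound~\eqref{eq:Gevrey} is uniform on the unit ball of $E_0$, where this function is holomorphic in $f$ by Vitali's theorem. By Cauchy's formula, the derivatives satisfy bounds of the same form, and Theorem~\ref{thm:NS} applies to them.\qed

\end{document}
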